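\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand\epsilon{\varepsilon}
\renewcommand\phi{\varphi}
\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Simplices in normed spaces of polynomial dimension]{On isometric embeddings of Euclidean simplices into normed spaces of polynomial dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the $m$ vertices of a Euclidean simplex whose heights are at least $\tau$ times its diameter embed isometrically into every normed space of dimension at least $(m/\tau)^{C/\tau^2}$. We also show that no bound polynomial in both $m$ and $1/\tau$ is possible.
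\end{abstract}

\maketitle

\section{Introduction}

This paper is about the following quantitative form of the finite isometric Dvoretzky problem.

\begin{quest}\label{quest:main}
Let $Z$ be an $m$-point subset of $\ell_2$. How large must $n$ be for $Z$ to embed isometrically into every $n$-dimensional normed space?
\end{quest}

Ostrovskii asked whether infinite dimension is always enough, see \cite{KO}. Call a finite affinely independent subset of $\ell_2$ a \emph{simplex}. For simplices the answer is positive.

\begin{thm}[Shkarin \cite{Sh}; see also Kilbane \cite{K2}]\label{thm:old}
Every simplex embeds isometrically into every infinite-dimensional Banach space.
\end{thm}

Kilbane \cite{Kp} proved the analogue for almost every finite subset of $\ell_p$, $1<p<\infty$, and spaces that contain the $\ell_p^n$ uniformly. The method is to find a subspace that is almost isometric to $\ell_2^m$ or $\ell_p^N$, and then to remove the error by a topological argument. Brass \cite{B} and Dekster \cite{D} had used it earlier in finite dimensions. With the recent form of Dvoretzky's theorem due to Klartag and Moshe \cite{KM}, it answers Question \ref{quest:main} with $n=m^{O(m)}$ for simplices that are not too flat. It cannot give less than exponential dimension, since the almost Euclidean subspaces of $\ell_\infty^n$ have dimension $O(\log n)$.

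For the regular simplex, Question \ref{quest:main} is Petty's problem on equilateral sets \cite{P}. Here Swanepoel and Villa \cite{SV} obtained $n=\exp(C\log^2m)$ by finding a subspace close to either $\ell_2^m$ or $\ell_\infty^m$.

We obtain a polynomial bound for simplices of arbitrary shape, as long as they are not too flat. The \emph{thickness} of a simplex $Z$ with at least two vertices is its smallest height divided by its diameter, that is,
\[
\min_{z\in Z}\frac{\dist(z,\aff(Z\setminus\{z\}))}{\diam Z}.
\]

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that every simplex with $m$ vertices and thickness at least $\tau>0$ embeds isometrically into every normed space of dimension at least $(m/\tau)^{C/\tau^2}$.
\end{thm}

The regular simplex is included, but a thick simplex need not have any symmetry or be close to regular. Take any finite subset of the unit ball of $\ell_2$, and move each point a distance $\tau\le 1$ in a new orthogonal direction of its own. The result has thickness at least $\tau/3$. Random sets are also thick, and this gives a quantitative counterpart of Kilbane's theorem for $p=2$ (Corollary \ref{cor:random}).

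Klartag and Moshe showed that, for sections of fixed dimension, the dependence on the error in Dvoretzky's theorem is polynomial. One might therefore expect a bound polynomial in $m/\tau$. Our second theorem shows that there is none, even if a small distortion is allowed.

\begin{thm}\label{thm:lower}
There is an absolute constant $c>0$ with the following property. For every sufficiently large $m$ there are a simplex $Z$ with $m$ vertices and thickness at least $1/m$, and a normed space $X$ of dimension at least $\exp(m^c)$, such that $Z$ does not embed into $X$ with distortion at most $1+1/m$.
\end{thm}

Section \ref{sec:def} lists the results that we quote. The difficulty in Theorem \ref{thm:main} is that there may be no subspace on which the norm is known accurately enough for a perturbation argument. Section \ref{sec:equal} provides a substitute. Theorem \ref{thm:equal} says that finitely many seminorms take a common positive value, provided that each of their unit balls cuts off nearly all of the Gaussian measure of the intersection of the others.

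In Section \ref{sec:main} we place the vertices at random, using a suitably chosen Gaussian measure, and condition on no edge being too long. There are two cases. Either the conditioned lengths are so concentrated that a perturbation argument works after all, or each edge imposes a substantial constraint of its own and Theorem \ref{thm:equal} applies. Section \ref{sec:lower} proves Theorem \ref{thm:lower}, with $X$ an explicit Orlicz space, and Section \ref{sec:open} contains consequences and questions.

Two ideas in Section \ref{sec:main} come from work on Dvoretzky's theorem. Paouris and Valettas \cite{PV} combined the Alon--Milman theorem, a topological balancing of coordinates, and hypercontractivity. Klartag and Moshe \cite{KM} chose a random operator subject to upper bounds on norms, and showed that those bounds are nearly attained.

\begin{rem}
Our results concern simplices. We do not settle Ostrovskii's question for affinely dependent sets.
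\end{rem}

\section{Notation and Classical Results}\label{sec:def}

\subsection{Normed Spaces:}
All spaces are real. We write $|\cdot|$ for a Euclidean norm, $\gamma$ for the standard Gaussian measure and $g$ for a standard Gaussian vector. The letters $c$ and $C$ denote positive absolute constants that may change from line to line. Constants implicit in $O(\cdot)$ are absolute.

We use the Dvoretzky--Rogers lemma (see \cite{MS}) and Gordon's form \cite{G} of the Dvoretzky--Milman theorem.

\begin{thm}\label{thm:dvor}
An $n$-dimensional normed space $X$ has a Euclidean structure with $\|\cdot\|\le|\cdot|$ in which there are at least $n/2$ orthonormal vectors $x_j$ with $\|x_j\|\ge1/4$. If $0<\epsilon<1/2$ and $\E\|g\|\ge C\sqrt m/\epsilon$, then there is a linear map $T:\ell_2^m\to X$ with $(1-\epsilon)|v|\le\|Tv\|\le|v|$ for all $v$.
\end{thm}

\subsection{Gaussian Inequalities:}
For $0\le\rho\le1$ let $U_\rho f(x)=\E f(\rho x+\sqrt{1-\rho^2}\,g)$. Relative entropy is denoted by $\mathcal H(\nu|\mu)$.

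\begin{thm}\label{thm:gauss}
The following hold in $\R^D$.
\begin{enumerate}
\item[(a)] (Royen \cite{R}.) If $A$ and $B$ are closed, convex and symmetric, then $\gamma(A\cap B)\ge\gamma(A)\gamma(B)$.
\item[(b)] (Nelson \cite{N}.) $\|U_\rho f\|_{L_2(\gamma)}\le\|f\|_{L_{1+\rho^2}(\gamma)}$.
\item[(c)] (Talagrand \cite{T2}; Otto and Villani \cite{OV}.) Let $\mu$ be $\gamma$, or $\gamma$ conditioned on a convex set of positive measure. Every probability measure $\nu$ has a coupling $(x,y)$ with $\mu$ such that $\E|x-y|^2\le2\mathcal H(\nu|\mu)$.
\end{enumerate}
\end{thm}

For $\mu=\gamma$, Talagrand's coupling is given by successive conditional quantiles, so it depends measurably on any parameters in $\nu$. Taking $\nu$ in (c) to be $\mu$ conditioned on $A$ gives
\begin{equation}\label{eq:dist}
\int\dist(x,A)^2\,d\mu(x)\le2\log\frac1{\mu(A)}.
\end{equation}
A change of variables shows that, for every Borel set $A\subset\R^D$,
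\begin{equation}\label{eq:dilate}
\gamma\big((1+1/D)A\big)\le e\,\gamma(A).
\end{equation}

\subsection{Topology:}
We need two standard equivalents of Brouwer's theorem. Let $\Delta=\{\alpha\in[0,1]^M:\sum\alpha_i=1\}$. The \emph{KKM lemma} says that closed sets $F_1,\dots,F_M\subset\Delta$ have a common point if every $\alpha\in\Delta$ lies in some $F_i$ with $\alpha_i>0$. The \emph{Poincar\'e--Miranda theorem} says that a continuous map $f:[0,1]^L\to\R^L$ has a zero if, for each $j$, we have $f_j(s)\le0$ when $s_j=0$ and $f_j(s)\ge0$ when $s_j=1$.

\section{A Theorem about Equal Values of Seminorms}\label{sec:equal}

The result of this section turns estimates of measure into exact equalities. It requires no smoothness.

\begin{thm}\label{thm:equal}
Let $M\ge2$ and $\Lambda\ge1$, and let $f_1,\dots,f_M$ be seminorms on $\R^D$ with $f_i\le\Lambda|\cdot|$. Put
\[
\Omega=\{x:f_j(x)\le1\text{ for all }j\},\qquad\Omega_i=\{x:f_j(x)\le1\text{ for all }j\ne i\}.
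\]
If $\gamma(\Omega_i)\ge(2\Lambda MD)^{2M}\gamma(\Omega)$ for every $i$, then $f_1(y)=\dots=f_M(y)>0$ for some $y$.
\end{thm}

We isolate the topological step, which will be used again.

\begin{lem}\label{lem:kkm}
Let $f_1,\dots,f_M$ be seminorms, and let $y_1,\dots,y_M$ be points with $f_j(y_i)\le1$ whenever $j\ne i$. If $\max_jf_j>1$ throughout the convex hull of the $y_i$, then $f_1(y)=\dots=f_M(y)>1$ for some $y$.
\end{lem}

\begin{proof}
Write $y(\alpha)=\sum\alpha_iy_i$, and let $F_i$ be the set of $\alpha\in\Delta$ with $f_i(y(\alpha))=\max_jf_j(y(\alpha))$. These closed sets cover $\Delta$. If $\alpha_i=0$ then $f_i(y(\alpha))\le1$ by convexity, so $\alpha\notin F_i$. By the KKM lemma the $F_i$ have a common point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equal}]
We look for points $y_i\in\Omega_i$ whose convex hull misses $\Omega$. We choose them at random, coupled as in Knothe's proof \cite{Kn} of the Brunn--Minkowski inequality.

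Let $\phi$ be the Gaussian density, and let $\mu_i$ be $\gamma$ conditioned on the interior of $\Omega_i$. Define $Y_i:(0,1)^D\to\Omega_i$ by successive quantiles: $Y_i^k(u)$ is the $u_k$-quantile of the $k$th coordinate under $\mu_i$, given that the earlier coordinates are $Y_i^1(u),\dots,Y_i^{k-1}(u)$. Each of these conditional densities is log-concave, so it is positive and continuous in the interior of its support. Thus $Y_i^k$ depends only on $u_1,\dots,u_k$, and has a positive continuous derivative in $u_k$. If $u$ is uniformly distributed then $Y_i(u)$ has law $\mu_i$, and multiplying the conditional densities gives
\[
\phi(Y_i)\prod_k\partial_kY_i^k=\gamma(\Omega_i).
\]

For $\alpha\in\Delta$ put $Y_\alpha=\sum\alpha_iY_i$. The log-concavity of $\phi$ and the arithmetic--geometric mean inequality give
\[
\phi(Y_\alpha)\prod_k\partial_kY_\alpha^k\ge\prod_i\gamma(\Omega_i)^{\alpha_i}\ge\min_i\gamma(\Omega_i).
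\]
The integral of the left side over $\{u:Y_\alpha(u)\in A\}$ is at most $\gamma(A)$, as one sees by substituting in $u_D$, then in $u_{D-1}$, and so on. Hence, by \eqref{eq:dilate} and the hypothesis,
\begin{equation}\label{eq:onealpha}
\Pr\big(Y_\alpha\in(1+1/D)\Omega\big)\le e\,(2\Lambda MD)^{-2M}.
\end{equation}

The set $\Omega_i$ meets each ray from the origin in an initial segment, so polar coordinates give $\E|Y_i|^2\le D$. With probability at least $3/4$ we therefore have $|Y_i|\le2\sqrt{MD}$ for all $i$. Let $N=\lceil2\Lambda(MD)^{3/2}\rceil$ and $\Delta'=\Delta\cap N^{-1}\mathbb Z^M$. This set has at most $(N+1)^{M-1}\le(2\Lambda MD)^{2M-2}$ elements, so the probabilities in \eqref{eq:onealpha} add up to at most $e/16$ over $\Delta'$. We can thus fix $u$ such that $|Y_i|\le2\sqrt{MD}$ for all $i$ and $\max_jf_j(Y_{\alpha'})>1+1/D$ for all $\alpha'\in\Delta'$.

Every $\alpha\in\Delta$ is within $\ell_1$-distance $M/N$ of some $\alpha'\in\Delta'$, and then $f_j(Y_\alpha-Y_{\alpha'})\le1/D$ for all $j$. So $\max_jf_j(Y_\alpha)>1$ for all $\alpha\in\Delta$, and Lemma \ref{lem:kkm} applies.
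\end{proof}

\section{The Proof of Theorem \ref{thm:main}}\label{sec:main}

Fix a simplex $Z=\{z_1,\dots,z_m\}$ of diameter $1$ and thickness at least $\tau$. We may assume that $m\ge3$. There are $M=\binom m2$ \emph{edges} $e=(a,b)$, where $a<b$. Put $d_e=|z_a-z_b|$ and $u_e=(z_a-z_b)/d_e$, and let $H$ be the span of the $u_e$. It is enough to find a linear map $T:H\to X$ for which the numbers $\|Tu_e\|$ are equal and positive. A multiple of $z\mapsto T(z-z_1)$ is then an isometric embedding of $Z$.

Each $v\in H$ can be written uniquely as $\sum\lambda_a(v)z_a$ with $\sum\lambda_a(v)=0$. If $\lambda_a(v)\ne0$, then $v/\lambda_a(v)$ is the difference between $z_a$ and a point in the affine hull of the other vertices. Consequently
\begin{equation}\label{eq:thick}
|\lambda_a(v)|\le|v|/\tau.
\end{equation}
Throughout this section,
\[
R=m/\tau\ge3\qquad\text{and}\qquad\epsilon=R^{-10}.
\]

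Our first lemma shows that the usual perturbation argument does not need a whole Euclidean subspace. By convexity, polynomially many vectors are enough.

\begin{lem}\label{lem:approx}
There is a set of at most $R^4$ unit vectors in $H$ with the following property. If a linear map $T:H\to X$ satisfies $1-\epsilon\le\|Tv\|\le1$ on this set, then $Z$ embeds isometrically into $X$.
\end{lem}

\begin{proof}
For $e=(a,b)$, define a self-adjoint operator $S_e$ on $H$ by $\langle S_ev,v\rangle=-d_e^2\lambda_a(v)\lambda_b(v)$. Then $\|S_e\|\le\tau^{-2}$ by \eqref{eq:thick}. Let $\delta=\tau^4/(4M^2)$ and $B_e=(I+\delta S_e)^{1/2}$. We have $\|B_e-I\|\le\delta/\tau^2$, and
\[
|B_eu_e|^2=1+\delta,\qquad|B_eu_{e'}|^2=1\quad(e'\ne e).
\]
If $\bar B$ is the average of the $B_e$, then for each edge $e'$,
\[
|\bar Bu_{e'}|^2=\frac1M\sum_e|B_eu_{e'}|^2-\frac1M\sum_e|(B_e-\bar B)u_{e'}|^2\ge1+\frac\delta M-\frac{\delta^2}{\tau^4}.
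\]
Our set consists of the normalizations of the $M^2+M$ vectors $B_eu_{e'}$ and $\bar Bu_{e'}$.

Given $T$, define seminorms $f_e(B)=\|TBu_e\|$ on the operators on $H$, and put $\Phi=\sum_ef_e^2$. Then $f_{e'}(B_e)\le1$ for $e'\ne e$, and $\Phi(B_e)\le M+\delta$. Since $\epsilon\le\delta/(16M^2)$,
\[
\Phi(\bar B)\ge(1-\epsilon)^2\Big(M+\delta-\frac\delta{4M}\Big)\ge M+\delta-\frac\delta{2M}.
\]
If $B$ is a convex combination of the $B_e$, then $\bar B=\frac1MB+(1-\frac1M)B'$ for another such combination $B'$. As $\Phi$ is convex,
\[
\Phi(B)\ge M\Phi(\bar B)-(M-1)(M+\delta)\ge M+\delta/2.
\]
Thus $\max_ef_e(B)>1$. Lemma \ref{lem:kkm} gives an operator $B$ for which the $\|TBu_e\|$ are equal and positive.
\end{proof}

We next reduce to spaces whose distance from $\ell_\infty^L$ is polynomial in $R$, however large $L$ is. This is a form of the theorem of Alon and Milman \cite{AM}. The proof follows Talagrand \cite{T1}.

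\begin{lem}\label{lem:am}
Let $L$ be a positive integer and let $n=\dim X\ge(128L)^2$ be finite. Then either $Z$ embeds isometrically into $X$, or there is a linear map $V_0:\R^L\to X$ with
\[
\|x\|_\infty\le\|V_0x\|\le\Lambda\|x\|_\infty,\qquad\text{where }\Lambda=CR^{11}.
\]
\end{lem}

\begin{proof}
Take $x_1,\dots,x_k$, $k\ge n/2$, as in Theorem \ref{thm:dvor}. By that theorem and Lemma \ref{lem:approx}, we may assume that $\E\|g\|\le CR^{11}$. Every functional $\phi$ of norm at most one satisfies $\sum_j|\phi(x_j)|\le\sqrt n$. Choose such functionals $\phi_j$ with $\phi_j(x_j)\ge1/4$.

Let $\xi_j$ be independent $\{0,1\}$-valued variables with mean $\eta=1/(16\sqrt n)$, and let $Y=\sup_{\|\phi\|\le1}\sum_j\xi_j|\phi(x_j)|$. Symmetrization and the contraction principle (see \cite{LT}) give
\[
\E Y\le\eta\sqrt n+2\,\E\Big\|\sum_j\pm x_j\Big\|\le1+3\,\E\|g\|.
\]
Call $j$ \emph{good} if $\xi_j=1$ and $\sum_{i\ne j}\xi_i|\phi_j(x_i)|\le1/8$. By Markov's inequality this has probability at least $\eta/2$. The number of good indices thus has mean at least $k\eta/2$, and its second moment is at most $2(k\eta)^2$. By the Paley--Zygmund inequality it is at least $k\eta/4\ge L$ with probability at least $1/32$. Fix an outcome for which this holds and $Y\le64\,\E Y$. For coefficients $a_j$ supported on $L$ good indices,
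\[
\tfrac18\max_j|a_j|\le\Big\|\sum_j a_jx_j\Big\|\le Y\max_j|a_j|.
\]
The lower bound follows by applying the $\phi_j$ for which $|a_j|$ is largest. Multiplying by $8$ gives $V_0$.
\end{proof}

We now choose the Gaussian measure. Given a linear map $V:\R^L\to X$, let $K=\{x:\|Vx\|\le1\}$ and let $\pi$ be the Euclidean nearest point map onto $K$. Put
\[
\zeta(x)=x-\pi(x),\qquad r^2=\E|\zeta(g)|^2,\qquad\kappa=\log\frac1{\gamma(K)}.
\]
Recall that
\begin{equation}\label{eq:normal}
\langle\zeta(x),y\rangle\le\langle\zeta(x),\pi(x)\rangle\qquad(y\in K).
\end{equation}
In particular $|\pi(x)|$ and $|\zeta(x)|$ are at most $|x|$. The map $\zeta$ is $1$-Lipschitz and is the gradient of the convex function $\frac12\dist(\cdot,K)^2$. So its derivative $D\zeta$ is almost everywhere symmetric, with eigenvalues in $[0,1]$.

\begin{lem}\label{lem:position}
Let $V_0$ be as in Lemma \ref{lem:am}, and suppose that $\Lambda\le L$ and $10\le q\le\sqrt L$. Then there is a linear map $V:\R^L\to X$ with $\|Vx\|\le\Lambda\|x\|_\infty$ such that $r>0$ and:
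\begin{enumerate}
\item[(i)] $\kappa\le Cq\log^2L$;
\item[(ii)] $\gamma((1-\epsilon)K)\le\exp\big(-\epsilon^2q^2/(2\Lambda^2r^2)\big)$;
\item[(iii)] if $r\ge1$, then $(\E|U_\rho\zeta(g)|^2)^{1/2}\le r\,(q^2/L)^{(1-\rho^2)/4}$ for $0\le\rho\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
For $s\in[0,1]^L$ let $V^sx=V_0(s_1x_1,\dots,s_Lx_L)$, with corresponding $K^s$, $\pi^s$ and $\zeta^s$. The point $\pi^s(x)$ depends continuously on $s$. Indeed, as $s'\to s$, limits of points of $K^{s'}$ lie in $K^s$, and each $y\in K^s$ is the limit of $y/\max(1,\|V^{s'}y\|)\in K^{s'}$. By dominated convergence, $\E|\zeta_j^s(g)|$ is continuous in $s$.

If $s_j=0$, then $K^s$ is invariant under translation in the $j$th direction, so $\zeta_j^s=0$. If $s_j=1$, then $|y_j|\le1$ on $K^s$, so $\E|\zeta_j^s(g)|\ge\E(|g_j|-1)_+>1/10\ge q/L$. By the Poincar\'e--Miranda theorem, some $V=V^s$ satisfies
\begin{equation}\label{eq:balance}
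\E|\zeta_j(g)|=q/L\qquad(j=1,\dots,L).
\end{equation}
For this $V$ we have $r>0$ and $\E\|\zeta(g)\|_1=q$.

(i) Gaussian integration by parts gives $\E\tr D\zeta(g)=\sum_j\E g_j\zeta_j(g)$. Split the $j$th term according to whether $|g_j|\le C\log L$. Use \eqref{eq:balance} on the first part, and $|\zeta_j(g)|\le|g|$ with the Cauchy--Schwarz inequality on the second. This gives $\E\tr D\zeta(g)\le Cq\log L$. Hence there is a set $A$ with $\gamma(A)\ge1/2$ on which $\tr D\zeta\le Cq\log L$ and $\|\zeta\|_1\le4q$.

Let $\eta=1/(4\Lambda qL)$ and $F(x)=\pi(x)+\eta\zeta(x)=x-(1-\eta)\zeta(x)$. The map $F$ is Lipschitz and injective, $|F(x)|\le|x|$, and $F(A)\subset(1+1/L)K$. Since $1-(1-\eta)t\ge\eta^t$ for $t\in[0,1]$, we have $\det DF\ge\eta^{\tr D\zeta}$. By \eqref{eq:dilate} and a change of variables,
\[
e\,\gamma(K)\ge\gamma(F(A))\ge\int_A\det DF\,d\gamma\ge\tfrac12\,\eta^{Cq\log L}.
\]
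As $\log(1/\eta)\le C\log L$, this proves (i).

(ii) The set $K$ contains the cube $[-1/\Lambda,1/\Lambda]^L$. So for $y\in(1-\epsilon)K$, two applications of \eqref{eq:normal} give
\[
\langle\zeta(x),x-y\rangle\ge\epsilon\langle\zeta(x),\pi(x)\rangle\ge\epsilon\|\zeta(x)\|_1/\Lambda.
\]
Thus $|\zeta(x)|\dist(x,(1-\epsilon)K)\ge\epsilon\|\zeta(x)\|_1/\Lambda$. By the Cauchy--Schwarz inequality, $\E\dist(g,(1-\epsilon)K)^2\ge\epsilon^2q^2/(\Lambda r)^2$. Now apply \eqref{eq:dist}.

(iii) Let $\theta=(1-\rho^2)/(1+\rho^2)$. By Theorem \ref{thm:gauss}(b), H\"older's inequality and \eqref{eq:balance},
\[
\sum_j\|U_\rho\zeta_j\|_{L_2}^2\le\sum_j\|\zeta_j\|_{L_1}^{2\theta}\|\zeta_j\|_{L_2}^{2-2\theta}\le(q^2/L)^\theta r^{2-2\theta}.
\]
The claim follows because $\theta\ge(1-\rho^2)/2$, $q^2\le L$ and $r\ge1$.
\end{proof}

Let $G:H\to\R^L$ be a standard Gaussian matrix. On the space of such matrices, which has dimension $D=(m-1)L$, define the seminorms $f_e(G)=\|VGu_e\|$. They are bounded by $\Lambda$ times the Hilbert--Schmidt norm. Let $\Omega$ and $\Omega_e$ be as in Theorem \ref{thm:equal}.

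The next lemma is the main step. If we impose every constraint except that of the edge $e$, then the two endpoints of $e$ are conditionally independent. By (iii), $\zeta$ can hardly be predicted without seeing both endpoints. The other constraints therefore do little to move $Gu_e$ towards $K$.

\begin{lem}\label{lem:edge}
Let $V$ be as in Lemma \ref{lem:position}. If $r\ge1$ and
\begin{equation}\label{eq:cond}
32M\kappa\le(L/q^2)^{\tau^2/4},
\end{equation}
then $\gamma(\Omega_e)\ge\exp(r^2/8)\,\gamma(\Omega)$ for every edge $e$.
\end{lem}

\begin{proof}
Let $e=(a,b)$ and $\sigma=\tau/\sqrt2$. By \eqref{eq:thick}, the quadratic form $|v|^2-\sigma^2\lambda_a(v)^2-\sigma^2\lambda_b(v)^2$ is nonnegative. Write it as $|Jv|^2$ for an operator $J$ on $H$. Comparing covariances, we may realize $G$ as
\[
Gv=WJv+\sigma\lambda_a(v)g_a+\sigma\lambda_b(v)g_b,
\]
where $W:H\to\R^L$ and $g_a,g_b\in\R^L$ are independent and standard Gaussian. Write $\omega=(W,g_a,g_b)$ and $\beta=\sigma/d_e$. Then
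\[
Gu_e=\ell(\omega):=WJu_e+\beta g_a-\beta g_b,\qquad|Ju_e|^2+2\beta^2=1.
\]
In particular $\ell$ is a linear contraction. Also $\beta^2\ge\tau^2/2$.

Let $\mu$ be the law of $\omega$ conditioned on the convex event $G\in\Omega_e$. Then
\[
\mu(\ell^{-1}K)=\frac{\gamma(\Omega)}{\gamma(\Omega_e)}\qquad\text{and}\qquad\mathcal H(\mu|\gamma)=\log\frac1{\gamma(\Omega_e)}\le M\kappa,
\]
where the inequality is Theorem \ref{thm:gauss}(a). For $e'\ne e$, the vector $Gu_{e'}$ involves at most one of $g_a$ and $g_b$. Hence, under $\mu$, the vectors $g_a$ and $g_b$ are conditionally independent given $W$.

From now on let $\omega$ have law $\mu$. We couple it with a standard Gaussian $\omega'=(W',g_a',g_b')$ by applying Theorem \ref{thm:gauss}(c) three times. First couple $W$ with $W'$. Then, given $(W,W')$, couple the conditional law of $g_a$ given $W$ with a standard Gaussian $g_a'$, and independently do the same for $g_b$. The chain rule for relative entropy gives $\E|\omega'-\omega|^2\le2M\kappa$. By construction,
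\begin{itemize}
\item $g_b'$ is independent of $(W,W',g_a,g_a')$;
\item $g_a'$ is independent of $(W,W',g_b,g_b')$.
\end{itemize}

Put $x=\ell(\omega')$, which is a standard Gaussian vector. We have $x-\ell(\omega)=w_1+w_2$, where
\[
w_1=(W'-W)Ju_e+\beta(g_a'-g_a),\qquad w_2=-\beta(g_b'-g_b),
\]
and $\E|w_i|^2\le2M\kappa$. Let $\rho=\sqrt{1-\beta^2}$. Then $x=\rho\xi-\beta g_b'$, where $\xi$ is a standard Gaussian vector determined by $(W',g_a')$. Integrating out $g_b'$, and using Lemma \ref{lem:position}(iii) and \eqref{eq:cond}, we get
\[
\E\langle\zeta(x),w_1\rangle=\E\langle U_\rho\zeta(\xi),w_1\rangle\le r\,(q^2/L)^{\tau^2/8}\sqrt{2M\kappa}\le r/4.
\]
Integrating out $g_a'$ instead gives $\E\langle\zeta(x),w_2\rangle\le r/4$.

By \eqref{eq:normal}, every $y\in K$ satisfies $\langle\zeta(x),\ell(\omega)-y\rangle\ge|\zeta(x)|^2-\langle\zeta(x),w_1+w_2\rangle$. Therefore
\[
\E\big[\,|\zeta(x)|\dist(\ell(\omega),K)\big]\ge r^2-r/2\ge r^2/2.
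\]
Since $\ell$ is a contraction, the Cauchy--Schwarz inequality gives
\[
\E\dist(\omega,\ell^{-1}K)^2\ge\E\dist(\ell(\omega),K)^2\ge r^2/4.
\]
Now \eqref{eq:dist}, applied to $\mu$, yields $\mu(\ell^{-1}K)\le\exp(-r^2/8)$.
\end{proof}

It remains to choose the parameters.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $t$ be a sufficiently large absolute constant. The constants $C$ below do not depend on $t$. Put
\[
q=t^4R^{57},\qquad L=\lceil R^{t/\tau^2}\rceil.
\]
It suffices to embed $Z$ into every space $X$ of dimension $(128L)^2$. For large $t$ we have $10\le q\le\sqrt L$, $\max(\Lambda,M,m)\le L$ and $\log L\le2tR^3$. By Lemma \ref{lem:am} we may assume that $V_0$ exists. Take $V$ from Lemma \ref{lem:position}, so that $\kappa\le Ct^2R^6q$.

\emph{Case 1: $r^2\le160tR^5$.} Let $v_1,\dots,v_k$, $k\le R^4$, be the unit vectors of Lemma \ref{lem:approx}. By Theorem \ref{thm:gauss}(a), the probability that every $Gv_i$ lies in $K$ is at least
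\[
\exp(-k\kappa)\ge\exp(-Ct^2R^{10}q).
\]
By Lemma \ref{lem:position}(ii), the probability that some $Gv_i$ lies in $(1-\epsilon)K$ is at most
\[
R^4\exp\Big(-\frac{q^2}{CtR^{47}}\Big)=R^4\exp(-t^3R^{10}q/C).
\]
For large $t$ the second bound is smaller than the first. So for some $G$, the map $T=VG$ satisfies the hypothesis of Lemma \ref{lem:approx}.

\emph{Case 2: $r^2>160tR^5$.} We have $32M\kappa\le Ct^2R^8q$ and $(L/q^2)^{\tau^2/4}\ge R^{t/4}/q$. Thus \eqref{eq:cond} holds once $R^{t/4}\ge Ct^{10}R^{122}$, which is true for large $t$ and all $R\ge3$. Moreover,
\[
2M\log(2\Lambda MD)\le10R^2\log L\le20tR^5<r^2/8.
\]
By Lemma \ref{lem:edge}, the hypothesis of Theorem \ref{thm:equal} holds. So there is a matrix $G$ for which the numbers $\|VGu_e\|$ are equal and positive, as required.
\end{proof}

\section{The Proof of Theorem \ref{thm:lower}}\label{sec:lower}

Let $p$ be a large integer, and define
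\[
\psi(t)=\int_1^2|t|^{p\theta}\,d\theta.
\]
Let $\ell_\psi^n$ be $\R^n$ with unit ball $\{x:\sum\psi(x_j)\le1\}$. We will use the inequalities
\begin{equation}\label{eq:growth}
s^{2p}\psi(t)\le\psi(st)\le s^p\psi(t)\qquad(0\le s\le1).
\end{equation}
Write $[k,z]$ for the point $(k,z/(2\sqrt p))$ of $\R\times\R^p$, and let
\[
S=\{[k,z]:k\in\{-2,\dots,2\},\ z\in\mathbb Z^p,\ \|z\|_1\le4\}.
\]
We call $k$ the \emph{level} of $[k,z]$. Two points of $S$ whose levels differ by $l\ge1$ are at distance between $l$ and $l+8/p$. Put
\[
N=|S|^2=O(p^8),\qquad A=\log(pN)=O(\log p),\qquad\epsilon=e^{-500A}\ge p^{-C}.
\]

\begin{thm}\label{thm:orlicz}
If $p$ is sufficiently large and $n\le\exp(p^{1/3})$, then $S$ does not embed into $\ell_\psi^n$ with distortion at most $1+\epsilon$.
\end{thm}

The proof shows that a typical coordinate of such an embedding would nearly satisfy a certain equation for a whole range of exponents $p\theta$. The following lemma rules this out.

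\begin{lem}\label{lem:calc}
Let $h(\theta)$ be the average of $e^{\theta\xi}$ over a finite list of real numbers $\xi$, at least half of which are at most $-1/3$. Then, for every $u\ge0$,
\[
\int_1^2e^{-u\theta}(h(\theta)-1)^2\,d\theta\ge\frac c{(1+u)^2}\int_1^2e^{-u\theta}\,d\theta.
\]
\end{lem}

\begin{proof}
The function $\phi(y)=ye^y-e^y+1$ is nonnegative, and decreasing for $y<0$. Let $c_1=\phi(-1/3)/2$. Averaging $\phi(\theta\xi)$ over the list gives $\theta h'-h+1\ge c_1$ on $[1,2]$. So $h'\ge c_1/4$ wherever $|h-1|\le c_1/2$.

Let $l=1/(1+u)$. Since $h$ is convex, the set of $\theta\in[1,2]$ with $|h(\theta)-1|\le c_1l/16$ has diameter at most $l/2$. Integrating over the rest of $[1,1+l]$ shows that the left side is at least $cl^3e^{-u}$. The integral on the right is at most $2le^{-u}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orlicz}]
Suppose that $F=(F_1,\dots,F_n):S\to\ell_\psi^n$ satisfies $(1-\epsilon)|P-Q|\le\|F(P)-F(Q)\|\le|P-Q|$. Define the \emph{slopes} $s_j(P,Q)=(F_j(Q)-F_j(P))/|P-Q|$. By \eqref{eq:growth},
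\begin{equation}\label{eq:modular}
1-2p\epsilon\le\sum_j\psi(s_j(P,Q))\le1.
\end{equation}
Let $\lambda_j$ be the Lipschitz constant of $F_j$. Summing \eqref{eq:modular} over all pairs gives $\sum_j\psi(\lambda_j)\le N$.

\emph{Step 1: discarding some coordinates.} Suppose that the midpoint of two distinct points $P,Q\in S$ lies in $S$. Let $\alpha$ and $\beta$ be the slopes of $F_j$ on the two halves of the segment, so that $s_j(P,Q)=(\alpha+\beta)/2$. If $\mu=\max(|\alpha|,|\beta|)>0$, then
\begin{equation}\label{eq:defect}
\frac{\psi(\alpha)+\psi(\beta)}2-\psi\Big(\frac{\alpha+\beta}2\Big)\ge\frac{(\alpha-\beta)^2}{8\mu^2}\,\psi(\mu).
\end{equation}
Indeed, for every exponent $s\ge2$,
\[
\Big|\frac{\alpha+\beta}2\Big|^s=\Big(1-\frac{(\alpha-\beta)^2}{2(\alpha^2+\beta^2)}\Big)^{s/2}\Big(\frac{\alpha^2+\beta^2}2\Big)^{s/2}\le\Big(1-\frac{(\alpha-\beta)^2}{4\mu^2}\Big)\frac{|\alpha|^s+|\beta|^s}2.
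\]
Let $D_j$ be the sum of the left side of \eqref{eq:defect} over all such segments. By \eqref{eq:modular}, $\sum_jD_j\le2p\epsilon N$.

Let $\mathcal E=\{\pm e_1,\dots,\pm e_p\}\subset\mathbb Z^p$. The \emph{test segments} are those from the origin to $[1,2a]$, where $a\in\mathcal E\cup\{0\}$. Call $j$ \emph{tame} if $\lambda_j>0$, if $D_j\le\sqrt\epsilon\,\psi(\lambda_j)$, and if the slope $s$ of $F_j$ on some test segment satisfies $\psi(s)\ge\psi(\lambda_j)/(pN)$. For a test segment, the indices that are not tame contribute at most $2pN\sqrt\epsilon+1/p$ to \eqref{eq:modular}. Hence
\begin{equation}\label{eq:tame}
\sum_{j\text{ tame}}\psi(s_j(0,[1,2a]))\ge1-3/p\qquad(a\in\mathcal E\cup\{0\}).
\end{equation}

\emph{Step 2: a tame coordinate is nearly additive.} Fix a tame $j$ and write $\lambda=\lambda_j$. For any bisected segment as above,
\begin{equation}\label{eq:straight}
\mu\ge\lambda(1-50A/p)\quad\text{implies}\quad|\alpha-\beta|\le\lambda/p^2.
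\end{equation}
This is because \eqref{eq:growth} gives $\psi(\mu)\ge e^{-200A}\psi(\lambda)$, and then \eqref{eq:defect} gives $(\alpha-\beta)^2\le8\lambda^2e^{-50A}$.

By tameness and \eqref{eq:growth}, after changing the sign of $F_j$ if necessary, some test segment from $0$ to $v$ has slope at least $\lambda(1-A/p)$. The points $kv$, $|k|\le2$, lie in $S$.Ertending along this line by \eqref{eq:straight}, we find that
\[
F_j(2v)-F_j(-2v)\ge4\lambda(1-2A/p).
\]
Let $P\in S$ have level $k\in\{-1,0,1\}$. Applying the Lipschitz bound between $P$ and each of $\pm2v$ gives
\[
-\lambda(8A+8)/p\le F_j(P)-F_j(-2v)-\lambda(k+2)\le8\lambda/p.
\]
So along any segment from level $-1$ to level $0$, or from level $0$ to level $1$, the increment of $F_j$ is $\lambda(1+O(A/p))$ and the slope is at least $\lambda(1-32A/p)$. In particular, \eqref{eq:straight} applies to every bisected segment from level $-1$ to level $1$.

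For $a\in\mathcal E$ and $b\in\mathcal E\cup\{0\}$, the point $[0,a+b]$ bisects both the segment from $[-1,0]$ to $[1,2a+2b]$ and the segment from $[-1,2a]$ to $[1,2b]$. Put $y(w)=F_j([1,2w])-F_j(0)$. It follows that
\[
y(a+b)-y(b)=F_j([-1,2a])-F_j([-1,0])+O(\lambda/p^2).
\]
Comparing with the case $b=0$, we get $y(a+b)+y(0)=y(a)+y(b)+O(\lambda/p^2)$.

Let $t_j=y(0)\in(0,1]$. For $w\in\mathcal E\cup(\mathcal E+\mathcal E)$, define $\xi_j(w)$ by $s_j(0,[1,2w])=t_je^{\xi_j(w)/p}$. Since $|[1,2w]|^2=1+|w|^2/p$ and $y(w)/y(0)=1+O(A/p)$,
\[
\xi_j(w)=p\Big(\frac{y(w)}{y(0)}-1\Big)-\frac{|w|^2}2+O(A^2/p).
\]
Therefore
\begin{equation}\label{eq:additive}
\xi_j(a)+\xi_j(b)=\xi_j(a+b)+\langle a,b\rangle+O(A^2/p)\qquad(a,b\in\mathcal E).
\end{equation}

\emph{Step 3: the contradiction.} For tame $j$ let $h_j(\theta)$ be the average of $e^{\theta\xi_j(a)}$ over $a\in\mathcal E$. For a function $f$ of $j$ and $\theta$, write
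\[
I(f)=\sum_{j\text{ tame}}\int_1^2t_j^{p\theta}f(j,\theta)\,d\theta.
\]
By \eqref{eq:modular} and \eqref{eq:tame}, we have $I(1)\le1$, $I(h)\ge1-3/p$ and $I(e^{\theta\xi(a+b)})\le1$. Expand $h^2$ as an average over pairs $(a,b)$ and apply \eqref{eq:additive}. Only a fraction $1/(2p)$ of the pairs have $\langle a,b\rangle>0$, so $I(h^2)\le1+O(A^2/p)$. Hence
\[
I((h-1)^2)=O(A^2/p).
\]

On the other hand, \eqref{eq:additive} with $b=-a$ shows that one of $\xi_j(a)$ and $\xi_j(-a)$ is at most $-1/3$. So Lemma \ref{lem:calc} applies to $h_j$, with $u=-p\log t_j$. By \eqref{eq:tame}, the tame indices with $\psi(t_j)\ge1/(4n)$ satisfy $\sum\psi(t_j)\ge1/2$. For each of them $t_j^p\ge\psi(t_j)$, and so $u\le\log4n$. Thus
\[
I((h-1)^2)\ge c\,(1+\log4n)^{-2}\ge c\,p^{-2/3}.
\]
For large $p$ the two estimates are incompatible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Given a large $m$, let $p$ be the largest integer for which $3/\epsilon\le m$. Then $p\ge m^c$, and $m$ exceeds both $|S|$ and $200p$. Take $m$ orthonormal vectors orthogonal to $\R^{p+1}$, and assign one of them, $e_P$, to each $P\in S$. Let $Z$ consist of the points $P+5e_P/m$ together with the $m-|S|$ unassigned vectors. Every height of $Z$ is at least $5/m$, and $\diam Z\le5$. So $Z$ has thickness at least $1/m$.

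Distinct points of $S$ are at least $1/(2\sqrt p)$ apart, so the map $P\mapsto P+5e_P/m$ has distortion at most $1+100p/m^2$. An embedding of $Z$ with distortion $1+1/m$ would therefore give an embedding of $S$ with distortion at most $1+3/m\le1+\epsilon$. By Theorem \ref{thm:orlicz}, we can take $X=\ell_\psi^n$ with $n=\lfloor\exp(p^{1/3})\rfloor$.
\end{proof}

\section{Further Remarks and Open Problems}\label{sec:open}

We first record the statement about random sets promised in the introduction.

\begin{cor}\label{cor:random}
With probability at least $1-Ce^{-cm}$, a set of $m$ independent standard Gaussian points in $\ell_2^{2m}$ embeds isometrically into every normed space of dimension at least $m^C$.
\end{cor}

\begin{proof}
Given the other points, each squared height is a noncentral $\chi^2$ variable with $m+2$ degrees of freedom. Each squared distance is twice a $\chi^2$ variable with $2m$ degrees of freedom. So, with the stated probability, all squared heights are at least $m/2$ and all squared distances are at most $8m$. The thickness is then at least $1/4$, and Theorem \ref{thm:main} applies.
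\end{proof}

Let $n(m,\tau)$ be the least $n$ such that every $n$-dimensional normed space contains, isometrically, every simplex with at most $m$ vertices and thickness at least $\tau$. Apply Theorem \ref{thm:main}, and Theorem \ref{thm:lower} with $\lfloor1/\tau\rfloor$ vertices. Together with the trivial bound coming from Euclidean space, they give
\[
\max\big(m-1,\exp(\tau^{-c})\big)\le n(m,\tau)\le m^{C/\tau^2}\qquad(1/m\le\tau\le c).
\]
In this range, $\log n(m,\tau)$ therefore lies between two fixed powers of $\tau^{-1}\log m$. We do not know the answer to the following.

\begin{quest}
For fixed $\tau$, is $n(m,\tau)$ bounded by a polynomial in $m$ whose degree does not depend on $\tau$?
\end{quest}

Affine independence is used in both cases of the proof of Theorem \ref{thm:main}, through \eqref{eq:thick}. The set $S$ shows that affinely dependent sets can need very large dimension, but it does not give an infinite-dimensional counterexample. We end with Ostrovskii's question.

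\begin{quest}
Is there a finite subset of $\ell_2$ that fails to embed isometrically into some infinite-dimensional Banach space?
\end{quest}

\end{document}
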